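\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,esint}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\po}{\partial\Omega}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bp}{\noindent{\it Proof}.\,\,}
\newcommand{\ep}{\hfill$\Box$\vskip 0.08in}
\newcommand{\step}[1]{\vskip 0.08in\noindent{\bf #1}.}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The range of solvability of the $L^p$ Dirichlet problem\\
for the polyharmonic equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exponents $p>2$ for which the $L^p$ Dirichlet problem for $\Delta^m$, $m\ge2$, is solvable in all Lipschitz domains of $\RR^n$ are known when $n\le 2m+2$. In higher dimensions the available counterexamples require $p>2m/(m-1)$, while the available interval of solvability shrinks to $p=2$ as $n\to\infty$.

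We show that neither of these bounds gives the true range in general. We prove:\\
(1) a weighted integral inequality, valid in arbitrary domains, whose constants do not depend on the dimension;\\
(2) solvability for $2\le p<2+c_m$ in every Lipschitz domain of every dimension, and a similar result for elliptic systems of order $2m$;\\
(3) failure of solvability for some $p<2m/(m-1)$ whenever $m\ge4$ and $n-2m$ exceeds an absolute constant.
\end{abstract}

\section{Introduction}

By a theorem of Dahlberg \cite{Da}, the Dirichlet problem for the Laplacian in a Lipschitz domain is solvable with boundary data in $L^2$. The maximum principle then gives all $p\ge2$. The $L^2$ theory has been carried over to the biharmonic equation (\cite{DKV}) and to equations and systems of any order (\cite{PV2}, \cite{Ve}). For such operators, however, the maximum principle may fail in Lipschitz domains of dimension four and higher, and the admissible exponents have to be found by other means.

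Let us formulate the problem. Suppose that $m\ge2$ and that $\Omega\subset\RR^n$ is a bounded Lipschitz domain, always taken with connected boundary. For functions with values in $\RR^M$ put
\begin{equation}\label{form}
\cB(u,v)=\int \mathcal A\nabla^m u\cdot\nabla^m v\,dx .
\end{equation}
Here $\mathcal A$ is a constant symmetric linear operator on $\RR^M\otimes(\RR^n)^{\otimes m}$ such that
\begin{equation}\label{ell}
\|\mathcal A\|\le\Lambda,\qquad
\mathcal A(\zeta\otimes\xi^{\otimes m})\cdot(\zeta\otimes\xi^{\otimes m})\ge|\zeta|^2|\xi|^{2m},
\quad \zeta\in\RR^M,\ \xi\in\RR^n .
\end{equation}
Let $\cL$ be the corresponding differential operator. The choice $M=1$, $\mathcal A=I$, $\Lambda=1$ gives $\cL=(-\Delta)^m$. For $G\in C_0^\infty(\RR^n)$ consider the variational solution of
\begin{equation}\label{bvp}
\cL u=0\ \mbox{ in }\Omega,\qquad u-G\in H_0^m(\Omega).
\end{equation}
We say that the $L^p$ Dirichlet problem is {\it solvable} in $\Omega$ if
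\begin{equation}\label{Dp}
\|N(\nabla^{m-1}u)\|_{L^p(\po)}\le C\sum_{k=0}^{m-1}\|\nabla^kG\|_{L^p(\po)}
\end{equation}
with $C$ independent of $G$. The nontangential maximal function $Nw(z)$ is the supremum of $|w|$ over $\Gamma(z)=\{x\in\Omega:\,|x-z|<\alpha\,{\rm dist}(x,\po)\}$, where $\alpha$ is a large number depending on $\Omega$. By \cite{PV2} and \cite{Ve}, the estimate (\ref{Dp}) holds for $p=2$. For $p\ge2$ it is equivalent to unique solvability with data in the space of $L^p$ Whitney arrays.

Denote by $p(m,n)$ the supremum of those $p$ for which the problem for $\Delta^m$ is solvable in every bounded Lipschitz domain of $\RR^n$. Pipher and Verchota (\cite{PV1}, \cite{PV3}) showed that $p(m,n)=\infty$ for $n\le3$, and gave counterexamples for $n\ge4$. Shen \cite{Sh1} proved solvability for $2\le p\le2(n-1)/(n-3)$, $n\ge4$, for all the operators above. These results determine $p(m,n)$ for $n\le2m+1$, and they give
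\begin{equation}\label{gap}
2+\frac4{n-3}\le p(m,n)\le p_m:=\frac{2m}{m-1},\qquad n\ge2m+1 .
\end{equation}
In \cite{Sh2} Shen showed that $p(m,n)=p_m$ also for $n=2m+2$, and for $m=2$, $n=7$. In \cite{Sh3} he improved the lower bound for $m=2$, $n\ge8$, to another one of the form $2+O(1/n)$. The higher dimensions were left open (see also the survey \cite{BM}).

Thus the upper bound in (\ref{gap}) is attained in all the cases that have been decided, while the lower bounds tend to $2$. This raises two questions. Is $p(m,n)=p_m$ for all $n\ge2m+1$? Is there, at least, one exponent $p>2$ that serves in all dimensions? We begin with the second question.

\begin{theorem}\label{t1}
For every $m\ge2$ there is $c_m>0$, depending on $m$ only, with the following property. Let $n\ge4$, let $\cL$ satisfy {\rm(\ref{ell})}, and let $\Omega\subset\RR^n$ be a bounded Lipschitz domain. Then the $L^p$ Dirichlet problem for $\cL$ is solvable in $\Omega$ whenever
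\[
2\le p<2+c_m/\Lambda .
\]
In particular, $p(m,n)\ge2+c_m$ for all $n$.
\end{theorem}

For second order systems, ranges of this kind come from $p$-ellipticity, that is, from the test function $|u|^{p-2}u$ (see \cite{DLP}). Higher order operators lack the corresponding positivity (\cite{LM}).

We use instead the idea of Mayboroda and Maz'ya \cite{MM1} (see also \cite{Ma}, \cite{MM2}). They test the equation with the solution multiplied by a weight. The weight is concentrated where the solution is to be estimated, and it is designed so that the resulting quadratic form is positive on {\it all} functions. The geometry of the domain then plays no role. Their weight is radial, and is built from a fundamental solution of an ordinary differential equation in the variable $\log|x|^{-1}$. An $L^p$ estimate calls for a weight that is large near many boundary points at once. We construct such weights as small powers of Riesz potentials, and show that the admissible power does not depend on $n$.

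The answer to the first question is negative.

\begin{theorem}\label{t2}
There is an absolute constant $n_0$ such that
\[
p(m,n)<\frac{2m}{m-1}\qquad\mbox{for all}\quad m\ge4,\quad n\ge2m+n_0 .
\]
More precisely, for such $m$ and $n$ there are a bounded Lipschitz domain $\Omega\subset\RR^n$, a function $G\in C_0^\infty(\RR^n)$ and an exponent $p<p_m$ such that the solution of {\rm(\ref{bvp})} with $\cL=(-\Delta)^m$ has $N(\nabla^{m-1}u)\notin L^p(\po)$.
\end{theorem}

The proof starts, as in \cite{MM1}, from the fundamental solution of the radial equation in the logarithmic variable. It shows that in high dimensions a polyharmonic function forced to vanish on a sphere becomes larger inside that sphere. H.~Li \cite{Li} recently used this effect to construct unbounded solutions in domains perforated by small balls. Those domains are not Lipschitz, and the singularity occurs at one point.

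To go below $p_m$ we need amplification near a set of dimension close to $n-1-2m$ on a Lipschitz graph. Our domain is the exterior of a self-similar bundle of thin vertical needles. Their horizontal sections fill several concentric spheres one after another, and the tips that lie over the inner spheres meet the field amplified by the outer ones.

We do not find the exact value of $p(m,n)$, and we do not decide whether $p(m,n)=p_m$ in all high dimensions when $m=2$ or $m=3$. Theorem~\ref{t1} is proved in \S\S2--4 and Theorem~\ref{t2} in \S\S5--7.

\section{Integral inequality and global estimate}

We first fix the notation. The symbol $\nabla^ku$ denotes the full array of derivatives $\partial_{i_1}\cdots\partial_{i_k}u$, with the Euclidean norm. Thus $|S\otimes S'|=|S||S'|$ for any two arrays, and $\|\nabla^ku\|_2=\|(-\Delta)^{k/2}u\|_2$, where $\|\cdot\|_2$ is the $L^2$ norm in the whole space. The ball of radius $r$ centered at $x$ is $B_r(x)$, $B_r=B_r(0)$, and
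\[
[u]_{x,r}:=\Bigl(\fint_{B_r(x)}|u|^2\Bigr)^{1/2}.
\]
Constants denoted by $C_m$ or $A_m$ depend on $m$ only. Constants denoted by $C$ or $c$ may also depend on $n$, on $\cL$ and, when a Lipschitz domain is given, on that domain.

In this section and the next one $b=2m+2$ and $n>2b$. Let $I_\alpha=(-\Delta)^{-\alpha/2}$ be the Riesz potential. The operator $\mathcal R_j=\nabla^jI_j$ has the symbol $(i\xi/|\xi|)^{\otimes j}$, so it preserves the $L^2$ norm. Hence the sublinear operator
\[
Tf:=\sum_{j=1}^m|\mathcal R_jf|
\qquad\mbox{satisfies}\qquad \|Tf\|_2\le m\|f\|_2 .
\]
A positive function $\mu$ will be called {\it admissible} if it belongs to $L^2(\RR^n)$ together with all its derivatives and
\begin{equation}\label{adm}
T\mu\le(2m+1)\mu\quad\mbox{in }\RR^n .
\end{equation}
For such a function we put
\[
\Phi=I_b\mu,\qquad \Phi_j=I_{b-j}\mu\quad(0\le j\le2m),\qquad
\omega_k=(\Phi_{2k}/\Phi)^{1/2}\quad(1\le k\le m).
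\]
All these functions are smooth and positive.

\begin{lemma}\label{l2.1}
Let $\mu$ be admissible and $1\le k\le m$. Then
\begin{gather}
\|\omega_kw\|_2\le\|\nabla^kw\|_2,\qquad w\in C_0^\infty(\RR^n),\label{hardy}\\[4pt]
|\nabla^k(\Phi^\eps)|\le C_m|\eps|\,\omega_k\Phi^\eps,\qquad -1\le\eps\le1.\label{chain}
\end{gather}
\end{lemma}

\bp Let $f\in C_0^\infty(\RR^n)$. Integrate the inequality
\[
2|f(x)f(x')|\le f(x)^2\,\frac{\Phi_{2k}(x')}{\Phi_{2k}(x)}+f(x')^2\,\frac{\Phi_{2k}(x)}{\Phi_{2k}(x')}
\]
against the positive kernel of $I_{2k}$. Since $I_{2k}\Phi_{2k}=\Phi$, we obtain $\|I_kf\|_2\le\|f/\omega_k\|_2$; this is the Schur test. For $f=\omega_k^2w$ it gives
\[
\|\omega_kw\|_2^2=\int fw\,dx\le\|I_kf\|_2\|\nabla^kw\|_2\le\|\omega_kw\|_2\|\nabla^kw\|_2,
\]
which is (\ref{hardy}).

Next, $\nabla^j\Phi=I_{b-j}\mathcal R_j\mu$. Therefore (\ref{adm}) implies $|\nabla^j\Phi|\le(2m+1)\Phi_j$ for $1\le j\le m$. Let $\pi_x$ be the probability measure on $(0,\infty)$ proportional to $t^{b/2-1}(e^{t\Delta}\mu)(x)\,dt$. The representation of $I_\alpha$ by the heat semigroup yields
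\[
\frac{\Phi_j(x)}{\Phi(x)}=\frac{\Gamma(b/2)}{\Gamma((b-j)/2)}\int_0^\infty t^{-j/2}\,d\pi_x(t),\qquad 0\le j\le2m .
\]
The numerical factors do not involve $n$. By H\"older's inequality,
\begin{equation}\label{holder}
|\nabla^j\Phi|/\Phi\le C_m\,\omega_k^{j/k},\qquad 1\le j\le k .
\end{equation}
Finally, $\Phi^{-\eps}\nabla^k(\Phi^\eps)$ is a sum over the partitions of $\{1,\dots,k\}$. Up to a permutation of indices, a partition into blocks of sizes $j_1,\dots,j_l$ contributes
\[
\eps(\eps-1)\cdots(\eps-l+1)\,\frac{\nabla^{j_1}\Phi}{\Phi}\otimes\dots\otimes\frac{\nabla^{j_l}\Phi}{\Phi}.
\]
As $j_1+\dots+j_l=k$, the estimate (\ref{chain}) follows from (\ref{holder}). \ep

We can now prove the weighted positivity on which Theorem~\ref{t1} rests.

\begin{proposition}\label{p2.2}
There is $A_m\ge b$ such that, for $\eps=1/(6A_m\Lambda)$, every admissible $\mu$ and every compactly supported $u\in H^m(\RR^n)$,
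\begin{equation}\label{pos}
\cB(u,\Phi^{2\eps}u)\ge\frac13\int_{\RR^n}\Phi^{2\eps}|\nabla^mu|^2\,dx .
\end{equation}
\end{proposition}

\bp We may assume that $u$ is smooth. Let $w=\Phi^\eps u$ and
\[
E_\pm=\Phi^{\mp\eps}\nabla^m(\Phi^{\pm\eps}w)-\nabla^mw .
\]
Use the Leibniz rule, then (\ref{chain}), and then (\ref{hardy}) for each component of $\nabla^{m-k}w$. This gives
\[
\|E_\pm\|_2\le C_m\eps\sum_{k=1}^m\binom mk\|\omega_k\nabla^{m-k}w\|_2\le A_m\eps\|\nabla^mw\|_2
\]
for any $\eps\in(0,1]$, with some $A_m\ge b$. For the stated value of $\eps$, Plancherel's theorem and (\ref{ell}) imply
\[
\cB(u,\Phi^{2\eps}u)=\int\mathcal A(\nabla^mw+E_-)\cdot(\nabla^mw+E_+)\,dx
\ge\Bigl(1-\frac13-\frac1{36}\Bigr)\|\nabla^mw\|_2^2 .
\]
On the other hand, $\|\Phi^\eps\nabla^mu\|_2=\|\nabla^mw+E_-\|_2\le\frac76\|\nabla^mw\|_2$. \ep

It remains to produce admissible functions that are large on a prescribed set. We do this by the iteration of Rubio de Francia \cite{RdF}, with cut-offs which keep the weight bounded away from that set.

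\begin{lemma}\label{l2.3}
Let $0<r\le1/2$, and let $f\ge0$ be supported in $\overline{B_1}$, with $\|f\|_2=1$. There is an admissible $\mu$ such that
\begin{gather}
\Phi(x)\ge c\,r^b\fint_{B_r(x)}f,\qquad x\in\RR^n,\label{low}\\[4pt]
\Phi(x)\ge c,\qquad\sum_{j=0}^m|\nabla^j\Phi(x)|\le C,\qquad 3\le|x|\le4,\label{ann}
\end{gather}
where $c$ and $C$ are independent of $f$ and $r$.
\end{lemma}

\bp Let $f_0=f$, and let $f_k$ be the product of $Tf_{k-1}$ and the characteristic function of $B_{2-1/(k+1)}$. Then $\|f_k\|_2\le m^k$. Away from the origin the kernel of $\mathcal R_j$ is $O(|x|^{-n})$. Hence, with $\psi(x)=(1+|x|)^{-n}$,
\[
Tf_k\le f_{k+1}+C(k+2)^{2n}m^k\psi .
\]
The function $\mu_1=\sum_{k\ge0}(2m)^{-k}f_k$ is therefore supported in $\overline{B_2}$ and satisfies
\[
\mu_1\ge f,\qquad\|\mu_1\|_2\le2,\qquad T\mu_1\le2m\mu_1+C\psi .
\]
Let $\mu_2=e^{\Delta}\sum_{k\ge0}(2m)^{-k}T^k\psi$. This function does not depend on $f$, and it lies in $L^2\cap L^\infty$. Moreover, $\mu_2\ge c\psi$ and $T\mu_2\le2m\mu_2$. Thus $\mu_1+C\mu_2$ satisfies (\ref{adm}) if $C$ is large enough.

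Let $\mu$ be the convolution of $\mu_1+C\mu_2$ with a nonnegative mollifier supported in $B_r$. It is admissible. The inequality $\Phi(x)\ge cr^{b-n}\int_{B_{2r}(x)}\mu$ gives (\ref{low}). The lower bound in (\ref{ann}) comes from $\mu_2$. The upper bound holds because $|\nabla^j\Phi|\le C\Phi_j$ and the mollification of $\mu_1$ is supported in $\overline{B_{5/2}}$. \ep

\section{Local energy estimates}

We shall use the Caccioppoli inequality in the following form. Its standard proof, which takes a power of a cut-off function for $\phi$, is omitted.

\begin{lemma}\label{l3.1}
Let $D\subset\RR^n$ be open and $u\in H^m_{loc}(D)$. Suppose that $\cB(u,\phi u)\le0$ for all nonnegative $\phi\in C_0^\infty(D)$. Then
\begin{equation}\label{cacc}
\sum_{k=0}^mr^k[\nabla^ku]_{x,4r/5}\le C[u]_{x,r}\qquad\mbox{whenever }B_r(x)\subset D .
\end{equation}
\end{lemma}

The lemma holds in every dimension. The next result requires no regularity of the boundary. In it $\eps$ is the number from Proposition~\ref{p2.2}, and
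\[
q:=\frac2{1-\eps}.
\]

\begin{proposition}\label{p3.2}
Let $\Omega\subset\RR^n$ be an open set. Suppose that $\cL u=0$ in $\Omega\cap B_5$ and that $\phi u\in H_0^m(\Omega)$ for all $\phi\in C_0^\infty(B_5)$. Extend $u$ by zero to $B_5\setminus\Omega$. Then
\begin{equation}\label{local}
\Bigl(\int_{B_1}[\nabla^mu]_{x,r}^q\,dx\Bigr)^{1/q}\le Cr^{-1/6}\|u\|_{L^2(B_5)},\qquad 0<r\le1/2 .
\end{equation}
\end{proposition}

\bp Take $f$ and $\Phi$ as in Lemma~\ref{l2.3}, and take $\phi\in C_0^\infty(B_4)$ equal to $1$ on $B_3$. The equation gives $\cB(u,\Phi^{2\eps}\phi^2u)=0$. The difference
\[
\cB(\phi u,\Phi^{2\eps}\phi u)-\cB(u,\Phi^{2\eps}\phi^2u)
\]
is an integral over $B_4\setminus B_3$. By (\ref{ann}) and (\ref{cacc}) it is at most $C\|u\|^2_{L^2(B_5)}$. Hence (\ref{pos}) implies
\[
\int_{B_3}\Phi^{2\eps}|\nabla^mu|^2\,dx\le C\|u\|^2_{L^2(B_5)} .
\]
By Fubini's theorem, Jensen's inequality and (\ref{low}),
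\[
\int_{B_1}f(x)^{2\eps}[\nabla^mu]_{x,r}^2\,dx
\le\int_{B_3}\Bigl(\fint_{B_r(x)}f\Bigr)^{2\eps}|\nabla^mu|^2\,dx
\le Cr^{-2\eps b}\|u\|^2_{L^2(B_5)} .
\]
Here $f^{2\eps}$ is an arbitrary nonnegative function of norm one in $L^{1/\eps}(B_1)$, and the exponent dual to $1/\eps$ is $q/2$. Since $\eps b\le1/6$, we obtain (\ref{local}). \ep

\section{Estimates for the nontangential maximal function}

Let $\Omega$ be a bounded Lipschitz domain. We denote by $\sigma$ the surface measure on $\po$ and write $\Sigma_r(z)=\po\cap B_r(z)$ for $z\in\po$.

\begin{proposition}\label{p4.1}
Let $n>2b$, $z_0\in\po$, and let $r>0$ be sufficiently small, depending on $\Omega$. Suppose that $u$ solves {\rm(\ref{bvp})} with $G=0$ in $B_{10r}(z_0)$, and put $u^*=N(\nabla^{m-1}u)$. Then
\begin{equation}\label{RH}
\Bigl(\fint_{\Sigma_r(z_0)}(u^*)^q\,d\sigma\Bigr)^{1/q}
\le C\sup_{s\ge r}\Bigl(\fint_{\Sigma_s(z_0)}(u^*)^2\,d\sigma\Bigr)^{1/2}.
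\end{equation}
\end{proposition}

\bp After a translation and a dilation, $z_0=0$ and $r=1/2$. Denote the supremum in (\ref{RH}) by $S$, and extend $u$ by zero. It vanishes on a fixed proportion of every ball in $B_5$ centered on $\po$, so Poincar\'e's inequality applies in such balls. In particular,
\begin{equation}\label{S}
\|u\|_{L^2(B_5)}\le C\|\nabla^{m-1}u\|_{L^2(B_5)}\le CS .
\end{equation}

Let $z\in\Sigma_{1/2}(0)$ and $x\in\Gamma(z)$. If $|x-z|>1/8$, then $x\in\Gamma(z')$ for all $z'$ in a surface ball of radius $c|x-z|$ contained in $\Sigma_{C|x-z|}(0)$. Hence $|\nabla^{m-1}u(x)|\le CS$.

For $s=2^{-j}$, $j\ge3$, let $u_s^*(z)$ be the supremum of $|\nabla^{m-1}u(x)|$ over $x\in\Gamma(z)$ with $s/2<|x-z|\le s$. Interior estimates and Poincar\'e's inequality give
\[
u_s^*(z)\le C[\nabla^{m-1}u]_{z,2s}\le Cs[\nabla^mu]_{z,2s}\le Cs[\nabla^mu]_{x',3s},
\qquad x'\in B_s(z).
\]
Raise this to the power $q$, average in $x'$ and integrate in $z$. By (\ref{local}) and (\ref{S}),
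\[
\int_{\Sigma_{1/2}(0)}(u_s^*)^q\,d\sigma\le Cs^{q-1}\int_{B_1}[\nabla^mu]_{x',3s}^q\,dx'\le Cs^{5q/6-1}S^q .
\]
The exponent of $s$ is positive, and summation in $j$ completes the proof. \ep

The passage from (\ref{RH}) to (\ref{Dp}) follows Shen \cite{Sh1}, \cite{Sh2}. We use the real variable lemma in the form of \cite[Theorem~3.1 and \S5]{AM}. Here $\mathcal M$ is the Hardy--Littlewood maximal operator on $\po$.

\begin{lemma}\label{l4.2}
Let $1<t<s$, and let $F,f\ge0$ be integrable on $\po$. Suppose that on each surface ball $\Sigma$ one has $F\le F_1+F_2$, where $F_1,F_2\ge0$ may depend on $\Sigma$ and
\[
\fint_\Sigma F_1\le C\inf_\Sigma\mathcal Mf,\qquad
\Bigl(\fint_\Sigma F_2^s\Bigr)^{1/s}\le C\inf_\Sigma\mathcal MF+C\inf_\Sigma\mathcal Mf .
\]
Then $\|F\|_{L^t(\po)}\le C'\bigl(\|f\|_{L^t(\po)}+\|F\|_{L^1(\po)}\bigr)$.
\end{lemma}

\noindent{\it Proof of Theorem~\ref{t1}}. If $n\le2b=4m+4$, the theorem of \cite{Sh1} quoted in the introduction covers $2\le p\le2+4/(4m+1)$. Assume that $n>2b$. Let $u$ solve (\ref{bvp}), and put $F=N(\nabla^{m-1}u)^2$ and $f=\sum_{k<m}|\nabla^kG|^2$.

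For surface balls of radius bounded from below, take $F_1=F$, $F_2=0$ and use the $L^2$ estimate. For a small ball $\Sigma=\Sigma_r(z)$, take a coordinate patch of $\po$ that contains $\Sigma_{20r}(z)$ and has size $Cr$. Choose a polynomial $\Pi$ of degree at most $m-2$ such that all the derivatives of $G-\Pi$ of order at most $m-2$ have zero mean on this patch. Let $\chi\in C_0^\infty(B_{20r}(z))$ be a standard cut-off equal to $1$ on $B_{10r}(z)$, and let $u_1$ be the solution with data $\chi(G-\Pi)$. The $L^2$ estimate and repeated use of Poincar\'e's inequality on the patch give
\[
\int_{\po}N(\nabla^{m-1}u_1)^2\,d\sigma\le C\int_{\Sigma_{Cr}(z)}f\,d\sigma .
\]
Proposition~\ref{p4.1} applies to $u_2=u-u_1-\Pi$. Hence the functions $F_i=2N(\nabla^{m-1}u_i)^2$ satisfy the hypotheses of Lemma~\ref{l4.2} with $s=q/2$. This proves (\ref{Dp}) for $2\le p<q$. Since $q>2+2\eps$, we may take $c_m=1/(3A_m)$, which is also less than $4/(4m+1)$. \ep

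\section{Potentials of concentric spheres}

From now on $\cL=(-\Delta)^m$, and $\cB$ is the form (\ref{form}) with $\mathcal A=I$. We write
\[
d=n-1,\qquad a=\frac{d-2m}2>0,\qquad x=(y,x_n)\in\RR^d\times\RR .
\]
Balls of $\RR^d$ centered at the origin are denoted by $B_r'$, and $\dot H^m$ is the completion of $C_0^\infty(\RR^d)$ in the norm $\|\nabla^m\cdot\|_2$.

For a continuous, compactly supported function $V\ge0$ on $\RR^d$, let
\begin{equation}\label{capV}
\capa V:=\min\Bigl\{\int_{\RR^d}\bigl(|\nabla^mU|^2+VU^2\bigr)\,dy:\ U-1\in\dot H^m\Bigr\}.
\end{equation}
The minimizer $U_V$ is the only solution of $(-\Delta)^mU+VU=0$ in $1+\dot H^m$. It is continuous, tends to $1$ at infinity, and depends continuously on $V$ in the uniform norm if the supports stay bounded. Testing the equation with $U_V-1$ gives $\capa V=\int VU_V\,dy$.

We shall let $V$ grow gradually. Given a continuous function $v\ge0$ with compact support in $B_1'\times(0,1)$, put
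\[
V_s(y)=\int_{-\infty}^sv(y,s')\,ds',\qquad s\in\RR .
\]
Differentiation of (\ref{capV}) shows that $\capa V_1=\iint v\,U_{V_s}^2\,dy\,ds$. The source of the counterexample is the fact that this integral can increase when the exponent $2$ is replaced by $p_m$.

\begin{proposition}\label{p5.1}
There is an absolute constant $a_0$ such that for $m\ge4$ and $a\ge a_0$ one can choose $v$ as above with
\begin{equation}\label{gain}
\int_0^1\!\!\int_{\RR^d}v(y,s)\,|U_{V_s}(y)|^{p_m}\,dy\,ds>\capa V_1 .
\end{equation}
\end{proposition}

\bp We look for a function $v$ radial in $y$. Both sides of (\ref{gain}) are multiplied by the same factor when $v$ is replaced by $r^{-2m}v(y/r,s)$, so the size of the support is immaterial.

Put $t=a\log|y|^{-1}$. Since
\[
(-\Delta)^m|y|^{\zeta-a}=|y|^{\zeta-a-2m}\prod_{j=0}^{m-1}\bigl((a+2j)^2-\zeta^2\bigr),
\]
a radial function $\phi=e^tw(t)$ in $\dot H^m$ satisfies
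\begin{equation}\label{radial}
\int_{\RR^d}|\nabla^m\phi|^2\,dy=c\int_\RR w\,\mathcal Pw\,dt,\qquad
\mathcal P=\prod_{j=0}^{m-1}\Bigl(\Bigl(1+\frac{2j}a\Bigr)^2-\frac{d^2}{dt^2}\Bigr).
\end{equation}
Let $g=g_{m,a}$ be the multiple of the bounded fundamental solution of $\mathcal P$ with $g(0)=1$. Then $g(t-t')$ is the reproducing kernel of a norm $\|\cdot\|$ on $H^m(\RR)$ whose square is proportional to (\ref{radial}).

Write $U_V=e^tw$ and $\gamma=p_m-2=2/(m-1)$. Up to a constant factor, the functional in (\ref{capV}) becomes
\begin{equation}\label{oneD}
\|w-e^{-t}\|^2+\int_\RR w^2\,d\mathfrak m ,
\end{equation}
where the measure $\mathfrak m$ is proportional to the image of $e^{2t}V\,dy$. Up to the same factor, the left-hand side of (\ref{gain}) becomes
\begin{equation}\label{oneDJ}
\int_0^1\!\!\int_\RR|e^tw|^\gamma\,w^2\,d(\partial_s\mathfrak m_s)\,ds ,
\end{equation}
where $w$ minimizes (\ref{oneD}) for $\mathfrak m=\mathfrak m_s$. The space $H^m(\RR)$ is compactly embedded in the continuous functions on any bounded interval. Hence the minimizers converge locally uniformly when measures with a common compact support converge weakly. It is therefore enough to make (\ref{oneDJ}) larger than the final minimum of (\ref{oneD}) using point masses, and to mollify afterwards.

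Take distinct points $t_0,\dots,t_J$. Increase the mass at $t_0$ from zero to a large value, then the mass at $t_1$, and so on. We compute in the limit in which these values tend to infinity; a strict inequality then persists for large finite values. Let $w_k$ be the minimizer at the beginning of stage $k$. Let $G_k$ be the reproducing kernel of the subspace of functions vanishing at $t_0,\dots,t_{k-1}$. Then $w_0=e^{-t}$, $G_0(t,t')=g(t-t')$, and
\begin{equation}\label{rec}
\begin{split}
w_{k+1}(t)&=w_k(t)-\frac{G_k(t,t_k)\,w_k(t_k)}{G_k(t_k,t_k)},\\[4pt]
G_{k+1}(t,t')&=G_k(t,t')-\frac{G_k(t,t_k)\,G_k(t_k,t')}{G_k(t_k,t_k)}.
\end{split}
\end{equation}
Put
\[
E_k=\frac{w_k(t_k)^2}{G_k(t_k,t_k)},\qquad u_k=e^{t_k}|w_k(t_k)| .
\]
A mass $\lambda$ at $t_k$ multiplies the value of the minimizer at $t_k$ by $\vartheta=(1+\lambda G_k(t_k,t_k))^{-1}$, and it raises the minimum by $(1-\vartheta)E_k$. Thus stage $k$ adds $E_k$ to the minimum, and it adds
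\[
\int_0^\infty(\vartheta u_k)^\gamma\,\vartheta^2w_k(t_k)^2\,d\lambda=\frac{E_ku_k^\gamma}{1+\gamma}
\]
to (\ref{oneDJ}). We take $t_k=3k$. Then $E_0=u_0=1$, and what we need is
\begin{equation}\label{crit}
\sum_{k=1}^JE_k\bigl(u_k^\gamma-1-\gamma\bigr)>\gamma .
\end{equation}
For the first term, (\ref{rec}) gives
\begin{equation}\label{E1}
u_1=|e^3g(3)-1|,\qquad E_1=\frac{(g(3)-e^{-3})^2}{1-g(3)^2}.
\end{equation}

As $a\to\infty$, the function $g_{m,a}$ tends to the normalized Fourier transform of $(1+\xi^2)^{-m}$. This is $e^{-|t|}P_m(|t|)$, where
\[
P_1=1,\qquad P_2=1+t,\qquad P_{m+1}=P_m+\frac{t^2P_{m-1}}{(2m-1)(2m-3)}.
\]
In this limit (\ref{E1}) yields the following values. The entries of the three middle columns are rounded down.
\[
\begin{array}{c|c|c|c|c|c}
m&P_m(3)&u_1&E_1&E_1(u_1^\gamma-1-\gamma)&\gamma\\ \hline
4&47/5&8.4&0.223&0.54&2/3\\
5&56/5&10.2&0.374&0.63&1/2\\
6&439/35&11.54&0.541&0.68&2/5
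\end{array}
\]
Hence (\ref{crit}) holds with $J=1$ for $m=5,6$ and large $a$.

For $m=4$ we take $J=2$. In the limit $g(3)=9.4\,e^{-3}$ and $g(6)=35.8\,e^{-6}$, and (\ref{rec}) gives $w_2(6)=0.1421\ldots$ and $G_2(6,6)=0.7592\ldots$. Thus $u_2>57$ and $E_2>0.026$. The second term in (\ref{crit}) exceeds $0.34$, and $0.54+0.34>2/3$.

It remains to treat all $m\ge7$ at once. Since $u^\gamma\ge1+\gamma\log u$, it suffices to have
\begin{equation}\label{logcrit}
E_1(\log u_1-1)>1 .
\end{equation}
For $m=7$ and $a\to\infty$ we find $P_7(3)=5221/385$, $u_1>12.56$ and $E_1>0.718$. The left-hand side of (\ref{logcrit}) is then greater than $1.09$. By (\ref{E1}) it grows if $g(3)$ is increased further. So we only need to check that $g_{m,a}(t)$ is nondecreasing in $m$.

The function $g=g_{m,a}$ is a multiple of a convolution of functions $e^{-c|t|}$, each of which is a mixture of Gaussians. Hence $g(t)=\int e^{-\lambda t^2}\,d\pi(\lambda)$ for a probability measure $\pi$ on $(0,\infty)$. By Chebyshev's inequality for monotone functions,
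\[
\tfrac12\bigl(g(t+t')+g(t-t')\bigr)\ge\int e^{-\lambda t^2}e^{-\lambda t'^2}\,d\pi(\lambda)\ge g(t)g(t').
\]
Now $g_{m+1,a}$ is a multiple of $g*\psi$, where $\psi(t)=e^{-(1+2m/a)|t|}$. Integrating the last inequality against $\psi(t')$, we get $(g*\psi)(t)\ge g(t)\,(g*\psi)(0)$. This means that $g_{m+1,a}\ge g_{m,a}$. \ep

\section{Solutions in the exterior of thin cylinders}

We shall replace the potential $V$ by Dirichlet conditions on many thin vertical cylinders. This section contains the two facts needed for that purpose. The first one says that a nearly constant solution remains nearly constant through any range of scales at which the cylinders have little capacity.

\begin{lemma}\label{l6.1}
There are $\beta_0\in(0,1)$ and $C_0$, depending on $m$ and $n$ only, with the following property. Let $0<\varrho\le r_1\le r_0$ and $x=(y,x_n)$. Suppose that $u$ satisfies {\rm(\ref{cacc})} in $B_{r_0}(x)$ and is polyharmonic there outside the cylinders $(y_i+\overline{B'_\varrho})\times\RR$, where $|y_i-y_j|\ge4\varrho$ for $i\ne j$. Suppose also that, for some $\beta\le\beta_0$,
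\[
\Theta(r):=\Bigl(\frac\varrho r\Bigr)^{d-2m}\#\{i:|y_i-y|\le3r\}
\le\beta\Bigl(\frac{r_1}r+\frac r{r_0}\Bigr),\qquad r_1\le r\le r_0 .
\]
Then for every $c\in\RR$
\begin{equation}\label{thin}
[u-c]_{x,r_1}\le C_0[u-c]_{x,r_0}+C_0\,\beta^{1/(n+2)}|c| .
\end{equation}
\end{lemma}

\bp Let $x=0$ and omit it from the notation. We first consider a single $r\in[r_1,r_0]$, and rescale so that $r=1$. Let $h$ be the polyharmonic function in $B_{1/2}$ with $u-h\in H_0^m(B_{1/2})$. By (\ref{cacc}), $\|u-h\|_{H^m(B_{1/2})}\le C[u]_1$.

Given $|f|\le1$, let $\phi\in H_0^m(B_{1/2})$ solve $(-\Delta)^m\phi=f$. Its derivatives up to order $m$ are bounded by $C$. Let $\chi$ be the sum of standard cut-off functions of the cylinders, equal to $1$ near them and supported in the doubled cylinders. Then $\|\chi\phi\|^2_{H^m(B_{1/2})}\le C\Theta$, and
\[
\int_{B_{1/2}}(u-h)f\,dx=\cB(u,\phi)=\cB(u,\chi\phi)\le C\Theta^{1/2}[u]_1 .
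\]
This bounds $u-h$ in $L^1$. Interpolation with $L^{2n/(n-2)}$ gives $[u-h]_{1/2}\le C\Theta^{1/(n+2)}[u]_1$.

The rest is a Campanato iteration. Put $o(r)=\min_{c'}[u-c']_r$. By the interior gradient estimate for $h$, there is $\theta=\theta(m,n)\in(0,1/4)$ such that
\[
o(\theta r)\le\tfrac12\,o(r)+C\Theta(r)^{1/(n+2)}[u]_r,\qquad r_1\le r\le r_0 .
\]
Let $X$ be the maximum of $[u-c]_r$ over the radii $r=\theta^jr_0\ge r_1$. Summing over these radii, we obtain
\[
\sum_jo(\theta^jr_0)\le2[u-c]_{r_0}+C\beta^{1/(n+2)}(X+|c|).
\]
The mean values of $u$ on $B_r$ and $B_{\theta r}$ differ by at most $Co(r)$. Hence $X\le[u-c]_{r_0}+C\sum_jo(\theta^jr_0)$. If $\beta_0$ is small, the term containing $X$ can be absorbed, and (\ref{thin}) follows. \ep

For a closed set $K$ and an open set $D$, we call $u\in H^m_{loc}(D)$ a {\it $K$-solution in $D$} if $u=0$ a.e. on $K\cap D$ and $\cB(u,\phi)=0$ for every $\phi\in H^m$ that has compact support in $D$ and vanishes a.e. on $K$. Such a function satisfies (\ref{cacc}).

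Let $F\subset\overline{B_2'}$ be a finite union of disjoint closed balls. Let $P_F$ be the function of least norm in $\dot H^m$ that equals $1$ on $F$, and put $\capa F=\|\nabla^mP_F\|_2^2$. The function $P_F$ is orthogonal to all functions vanishing on $F$. Consequently,
\begin{equation}\label{orth}
\|\nabla^m(P_{F'}-P_F)\|_2^2=\capa F'-\capa F\qquad\mbox{if }F\subset F'.
\end{equation}
The capacities of the closed neighborhoods of $F$ decrease to $\capa F$, because $\partial F$ is smooth. The distribution $(-\Delta)^mP_F$ is supported in $F$ and is bounded in the dual of $\dot H^m$. Therefore, uniformly in $F$,
\begin{equation}\label{decay}
|\nabla^kP_F(y)|\le C|y|^{2m-d-k},\qquad|y|\ge3,\quad 0\le k\le2m .
\end{equation}

Let $\nu\ge0$ be continuous, with compact support in $B_1'\times(0,\ell)$ for some $\ell>0$. For small $\rho>0$ define $\rho_*$ by $\rho_*^d=\rho^{d-2m}$, and note that $\rho/\rho_*\to0$ as $\rho\to0$. Choose finitely many points $z_i=(y_i,h_i)\in\supp\nu$, depending on $\rho$, so that
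\begin{equation}\label{points}
|y_i-y_j|\ge c_1\rho_*\quad(i\ne j),\qquad
\rho^{d-2m}\sum_i\delta_{z_i}\rightharpoonup\nu\,dx\quad\mbox{as }\rho\to0 .
\end{equation}
To do so, take the $y_i$ from the lattice $c_1\rho_*\ZZ^d$, where $c_1^{-d}>\max_y\int\nu(y,h)\,dh$. For a step function below $\nu$, assign the appropriate proportion of the lattice points to each of its boxes. Then pass to $\nu$ by a diagonal argument.

The second fact is a version of the homogenization theorem of Cioranescu and Murat \cite{CM}, and we prove it by their method.

\begin{lemma}\label{l6.2}
Let $F\subset F'\subset\overline{B_2'}$ be finite unions of disjoint closed balls, depending on $\rho$, whose capacities tend to the same limit $\kappa'$. Let $K_\rho$ be closed sets which, within a fixed open set $D$, satisfy
\begin{equation}\label{sandwich}
\bigcup_i(y_i+\rho F)\times(-\infty,h_i]\ \subset\ K_\rho\ \subset\
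\bigcup_i(y_i+\rho F')\times(-\infty,h_i+\ell\rho].
\end{equation}
If $K_\rho$-solutions $u_\rho$ converge to $u$ weakly in $H^m_{loc}(D)$ along a sequence $\rho\to0$, then
\[
(-\Delta)^mu+Wu=0\ \mbox{ in }D,\qquad W(y,x_n)=\kappa'\int_{x_n}^\infty\nu(y,h)\,dh .
\]
\end{lemma}

\bp Take $\zeta\in C_0^\infty(B'_{c_1/2})$ equal to $1$ near the origin, and put
\[
\zeta_i(y)=\zeta\Bigl(\frac{y-y_i}{\rho_*}\Bigr),\qquad
P_i(y)=P_F\Bigl(\frac{y-y_i}\rho\Bigr),\qquad Q_i=\zeta_iP_i .
\]
Define $Q_i'$ in the same way with $F'$ in place of $F$. There are $O(\rho^{2m-d})$ indices, and the $\zeta_i$ have disjoint supports. The Hardy and Friedrichs inequalities, (\ref{orth}) and (\ref{decay}) give
\begin{equation}\label{Q}
\begin{gathered}
\|\nabla^kQ_i\|_2^2+\|\nabla^kQ_i'\|_2^2\le C\rho_*^{2(m-k)}\rho^{d-2m},\qquad 0\le k\le m,\\[4pt]
\|\nabla^m(Q_i-Q_i')\|_2^2=o(\rho^{d-2m}),\qquad
\|\nabla^mQ_i\|_{L^1}\le C\rho_*^m\rho^{d-2m}.
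\end{gathered}
\end{equation}
Let $f_i=[(-\Delta)^m,\zeta_i]P_i$. By (\ref{decay}), $|f_i|\le C\rho^{d-2m}\rho_*^{-d}=C$. The distribution $(-\Delta)^mQ_i=\zeta_i(-\Delta)^mP_i+f_i$ has zero integral, so
\begin{equation}\label{fi}
\int f_i\,dy=-\rho^{d-2m}\capa F .
\end{equation}
Moreover, $\int\nabla^mQ_i\cdot\nabla^m\psi\,dy=\int f_i\psi\,dy$ whenever $\psi\in H^m(\RR^d)$ vanishes on $y_i+\rho F$.

Fix $\phi\in C_0^\infty(D)$ and $\delta>0$. Let $\theta$ be smooth, equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$, with $0\le\theta\le1$. For small $\rho$ the function $\phi\,\bigl(1-\sum_i\theta(x_n-h_i)Q_i'\bigr)$ vanishes on $K_\rho$. We use it as a test function and apply (\ref{Q}). This yields
\[
\cB(u_\rho,\phi)=\int\phi\,\nabla_y^mu_\rho\cdot H_\rho\,dx+O(\delta^{1/2})+o(1),\qquad
H_\rho=\sum_i\mathbf 1_{\{x_n<h_i\}}\nabla_y^mQ_i .
\]
The fields $H_\rho$ are bounded in $L^2_{loc}$ and tend to zero in $L^1_{loc}$, so they tend to zero weakly in $L^2_{loc}$. The difference $\phi\nabla_y^mu_\rho-\nabla_y^m(\phi u_\rho)$ converges strongly in $L^2$. Hence $\phi\nabla_y^mu_\rho$ may be replaced by $\nabla_y^m(\phi u_\rho)$. For almost every $x_n<h_i$, the function $\phi u_\rho$ vanishes on $y_i+\rho F$. Integrating first in $y$, we get
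\[
\cB(u_\rho,\phi)=\int\phi\,u_\rho\sum_i\mathbf 1_{\{x_n<h_i\}}f_i\,dx+O(\delta^{1/2})+o(1).
\]
By (\ref{points}) and (\ref{fi}), the sum converges to $-W$ in the weak$^*$ topology of $L^\infty$. Also, $\phi u_\rho\to\phi u$ in $L^1$. It remains to let $\rho\to0$ and then $\delta\to0$. \ep

\section{The counterexample}

In this section we prove Theorem~\ref{t2}. We fix $m\ge4$, a dimension $n\ge2m+2a_0+1$, and a function $v$ from Proposition~\ref{p5.1}. Only the inequality (\ref{gain}) will be used. The remaining parameters are chosen in the following order: $k$ and $\tau$; then $\ell$ and $\eta$; then $R$; and finally $\rho$, with the Lipschitz constant $L=L(\rho)$.

\step{Step I: normalization of the capacity} Let $\kappa=\capa V_1$, and define
\[
\lambda_0=\kappa^{-1}\capa\overline{B_1'},\qquad\lambda_{k+1}=\kappa^{-1}\capa(\lambda_kV_1).
\]
Using $1-P_{\overline{B_1'}}$ as a competitor in (\ref{capV}), we see that $\lambda_0\ge1$. Using $U_{V_1}$, which is not constant, we see that $\kappa\le\capa(\lambda V_1)<\lambda\kappa$ for $\lambda>1$. Hence $\lambda_k$ decreases to $1$. By (\ref{gain}) we can fix $k$ and $\tau>0$ so that the functions $U^s:=U_{\lambda_kV_s}$ satisfy
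\begin{equation}\label{gain2}
\frac1\kappa\iint v(y,s)\,\bigl(|U^s(y)|-2\tau\bigr)_+^{p_m}\,dy\,ds>1+\tau .
\end{equation}

\step{Step II: the limit problem} We turn $s$ into a slowly varying vertical coordinate. For $\ell\ge2$ put
\[
\nu(y,h)=\frac1{\kappa\ell}\,v\Bigl(y,1-\frac h\ell\Bigr),\qquad
W(y,x_n)=\lambda_kV_{1-x_n/\ell}(y).
\]
We claim that there are $\ell$ and $\eta\in(0,1/2)$ with the following property. Let $R\ge2\ell$, and suppose that $u\in H^m_{loc}(B_R)$
\begin{itemize}
\item[(i)] satisfies (\ref{cacc}) in $B_R$ and is polyharmonic for $|y|>2$;
\item[(ii)] solves $(-\Delta)^mu+Wu=0$ for $x_n>0$;
\item[(iii)] satisfies $[u-1]_{0,R}\le\eta$.
\end{itemize}
Then
\begin{equation}\label{slow}
|u(y,\ell(1-s))-U^s(y)|\le\tau,\qquad(y,s)\in\supp v .
\end{equation}

Suppose that this fails. Take counterexamples $u_j$, $R_j$, $s_j$ with $\ell_j\to\infty$, $\eta_j\to0$ and $s_j\to s\in(0,1)$, and let $\tilde u_j(y,x_n)=u_j(y,x_n+\ell_j(1-s_j))$. Apply Lemma~\ref{l6.1} with one cylinder and with $\varrho=2$, $r_0=R_j/2$, $r_1=r$, $\beta=2/r$. It gives
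\[
[\tilde u_j-1]_{0,r}\le C\eta_j+Cr^{-1/(n+2)},\qquad 2/\beta_0\le r\le R_j/2 .
\]
By interior estimates, a subsequence of $\tilde u_j$ converges locally uniformly to a solution $\tilde u$ of
\[
(-\Delta)^m\tilde u+\lambda_kV_s(y)\tilde u=0\quad\mbox{in }\RR^n .
\]
The difference $w=\tilde u-U^s(y)$ solves the same equation, so it satisfies (\ref{cacc}). Also, $[w]_{0,r}\to0$ as $r\to\infty$. Lemma~\ref{l6.1} with $c=0$ and $r_0\to\infty$ shows that $w=0$. This contradicts the failure of (\ref{slow}) and proves the claim.

Fix such $\ell$ and $\eta$. Take $\chi\in C_0^\infty(B_3')$ equal to $1$ near $\overline{B_2'}$. Then fix $R\ge\max\{2\ell,2/\beta_0\}$ so large that
\begin{equation}\label{R}
C_0(2/R)^{1/(n+2)}\le\eta/2,\qquad C_1R^{-a}\le\eta .
\end{equation}
Here $C_1$ is the constant that appears in (\ref{start}) below. It depends only on $m$, $n$ and $\chi$.

\step{Step III: the self-similar set} For small $\rho$ take points $z_i=(y_i,h_i)$ satisfying (\ref{points}). Define
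\[
F^0=\overline{B_1'},\qquad F^{j+1}=\bigcup_i(y_i+\rho F^j).
\]
These are finite unions of disjoint closed balls, and $F^{j+1}\subset F^j$. For each fixed $j$,
\begin{equation}\label{capF}
\capa F^j\to\lambda_j\kappa\qquad\mbox{as }\rho\to0 .
\end{equation}
Indeed, assume (\ref{capF}) for some $j$. The functions $P_{F^{j+1}}$ are bounded in $\dot H^m$. Apply Lemma~\ref{l6.2} in $D=\{x_n<0\}$ to $1-P_{F^{j+1}}(y)$, with $F=F'=F^j$. It shows that the only possible weak limit of these functions is $U=U_{\lambda_jV_1}$. Hence
\[
\capa F^{j+1}=\int\nabla^mP_{F^{j+1}}\cdot\nabla^m\chi\,dy\ \longrightarrow\ \int\lambda_jV_1U\,dy=\lambda_{j+1}\kappa .
\]

Now put $F=F^k$, $Z=F\times(-\infty,0]$ and $S_i(x)=z_i+\rho x$. Let $K_0$ be the closure of the union of $Z$ and all its images $S_{i_1}\cdots S_{i_j}Z$, $j\ge1$. For small $\rho$ we have $y_i+\rho F\subset F$ and $h_i+\rho\ell\le\ell$. Therefore
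\[
Z\subset K_0\subset F\times(-\infty,\ell].
\]
Choose $L=L(\rho)\ge3R$ so large that the closed $\ell/(\rho L)$-neighborhood $F'$ of $F$ is still a union of disjoint balls in $\overline{B_2'}$, and $\capa F'\le\capa F+\rho$. Let $\mathcal C=\{x:\,x_n\le-L|y|\}$ and $K=K_\rho=K_0+\mathcal C$. Then
\[
K=\{x:\,x_n\le\varphi(y)\},\qquad\varphi(y)=\max\{h-L|y-y'|:\ (y',h)\in K_0\},
\]
and $\varphi$ is Lipschitz with constant $L$. Since $\mathcal C$ is invariant under dilations,
\[
K=(Z+\mathcal C)\cup\bigcup_iS_iK .
\]

Three properties of $K$ follow. First, $\varphi(y)\le-2R$ for $|y|\ge2$. Second, (\ref{sandwich}) holds in the half-space $x_n>0$. Third, for small $\rho$ the balls $S_iB_R=B_{R\rho}(z_i)$ lie in $B_R\cap\{x_n>0\}$, their projections to $\RR^d$ are disjoint, and
\begin{equation}\label{self}
K\cap S_iB_R=S_i(K\cap B_R).
\end{equation}
Here we have used $\rho/\rho_*\to0$.

\step{Step IV: from one generation to the next} Let $C_*=\tau+\max_{\supp v}|U^s(y)|$. We claim that the following holds for all sufficiently small $\rho$. If $u$ is a $K$-solution in $B_R$ with $[u-1]_{0,R}\le\eta$, then there are a set of indices $I$ and numbers $c_i$, $0<|c_i|\le C_*$, such that
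\begin{equation}\label{next}
[u-c_i]_{z_i,R\rho}\le\eta|c_i|\quad(i\in I),\qquad
\rho^{d-2m}\sum_{i\in I}|c_i|^{p_m}\ge1+\tau .
\end{equation}

Otherwise there are counterexamples $u_\rho$ for a sequence $\rho\to0$. By (\ref{cacc}) we may assume that they converge to a function $u$, weakly in $H^m_{loc}(B_R)$ and strongly in $L^2_{loc}(B_R)$. The limit inherits properties (i) and (iii) of Step~II. It has property (ii) by Lemma~\ref{l6.2} and (\ref{capF}). Thus $u$ is continuous for $x_n>0$ and satisfies (\ref{slow}).

Put $c_i=u(z_i)$ and $I=\{i:|c_i|\ge\tau\}$. Then $|c_i|\le C_*$. By (\ref{points}), (\ref{slow}) and (\ref{gain2}),
\[
\liminf_{\rho\to0}\rho^{d-2m}\sum_{i\in I}|c_i|^{p_m}\ge\int(|u|-\tau)_+^{p_m}\,\nu\,dx>1+\tau .
\]
To obtain the first part of (\ref{next}), we apply Lemma~\ref{l6.1} to $u_\rho$ at $z_i$, with $\varrho=2\rho$ and $r_1=R\rho$. The separation of the points $y_j$ implies
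\[
\Theta(r)\le\Bigl(\frac{2\rho}r\Bigr)^{d-2m}\Bigl(1+C\frac{r^d}{\rho_*^d}\Bigr)\le\frac2R\,\frac{r_1}r+Cr^{2m}.
\]
So the lemma applies with $\beta=2/R$ for every sufficiently small $r_0$, independent of $\rho$. By (\ref{R}),
\[
[u_\rho-c_i]_{z_i,R\rho}\le C_0[u-c_i]_{z_i,r_0}+C_0[u_\rho-u]_{z_i,r_0}+\eta|c_i|/2 .
\]
Since $u$ is uniformly continuous near $\supp\nu$, we can fix $r_0$ so that the first term on the right is at most $\eta\tau/4$ for all $i$. The second term then tends to zero uniformly in $i$. Hence $u_\rho$ satisfies (\ref{next}) for small $\rho$, which is a contradiction.

We now fix such a $\rho$, and with it $L$ and $K$.

\step{Step V: lower bound for the maximal function} Let
\[
\Omega=\{(y,x_n):\ |y|<2R,\ \ \max\{\varphi(y),-2R\}<x_n<2R\}.
\]
This is a bounded Lipschitz domain with connected boundary, and $\Omega\cap B_R=B_R\setminus K$. Take $G\in C_0^\infty(\RR^n)$ equal to $1-\chi(y)$ in $B_{4R}$. Let $u$ be the solution of (\ref{bvp}), extended by $G$ outside $\Omega$. Then $u$ is a $K$-solution in $B_R$. We have
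\[
\|\nabla^m(u-G)\|_2\le\|\nabla^mG\|_{L^2(\Omega)}\le CR^{1/2},
\]
where $C$ depends only on $m$, $n$ and $\chi$. By the Friedrichs inequality in $B_{4R}$ and (\ref{R}),
\begin{equation}\label{start}
[u-1]_{0,R}\le C_1R^{m+1/2-n/2}=C_1R^{-a}\le\eta .
\end{equation}

Thus Step~IV applies to $u$. By (\ref{self}) and (\ref{next}), it applies again to each of the functions $c_i^{-1}u\circ S_i$, $i\in I$, and so on. Let $2\le p<p_m$. In each application $|c_i|^p\ge C_*^{p-p_m}|c_i|^{p_m}$. After $j$ generations we obtain a family $\mathcal F_j$ of balls $B=S_{i_1}\cdots S_{i_j}B_R$ with disjoint projections $B'\subset\RR^d$, and numbers $c_B$, such that
\begin{equation}\label{family}
|c_B|\le2\Bigl(\fint_B|u|^2\Bigr)^{1/2},\qquad
\rho^{j(d-2m)}\sum_{B\in\mathcal F_j}|c_B|^p\ge\bigl((1+\tau)C_*^{p-p_m}\bigr)^j .
\end{equation}

Each of these balls meets $K$. Hence every point of $B\cap\Omega$ lies at height at most $C\rho^j$ above the graph of $\varphi$. For large $j$, the vertical segment from that point to the graph ends on $\po$ and lies in the nontangential region of its endpoint. The function $u$ belongs to $H^m$ and vanishes below the graph. So Taylor's formula on almost every vertical line gives
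\[
|u(y,x_n)|\le C\rho^{j(m-1)}N(\nabla^{m-1}u)(y,\varphi(y))\qquad\mbox{a.e. in }B .
\]
Integrate over the projections $B'$, and use H\"older's inequality and (\ref{family}). Since $2m=(m-1)p_m$, we obtain
\[
\int_{\po}N(\nabla^{m-1}u)^p\,d\sigma
\ge c\,\rho^{j(d-(m-1)p)}\sum_{B\in\mathcal F_j}|c_B|^p
\ge c\Bigl((1+\tau)\bigl(\rho^{m-1}/C_*\bigr)^{p_m-p}\Bigr)^j,
\]
with $c>0$ independent of $j$. If $p<p_m$ is close enough to $p_m$, the right-hand side tends to infinity with $j$. Therefore $N(\nabla^{m-1}u)\notin L^p(\po)$, and the same is then true for all larger exponents. Theorem~\ref{t2} follows, with any $n_0\ge2a_0+1$. \ep

\end{document}
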